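\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\begin{document}

\title[Quadratic systems with an invariant algebraic curve]{Quadratic planar differential systems\\ with an invariant algebraic curve\\ have at most one limit cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper we prove that a real quadratic differential system having an invariant algebraic curve has at most one limit cycle. Nothing is assumed on the degree or on the singularities of the curve, and the limit cycle may or may not lie on it. As a consequence we prove the conjecture that a quadratic system has at most one algebraic limit cycle. We also show that the limit cycle is hyperbolic when the system has no real invariant straight line. The proof combines an identity for the cofactor, which does not depend on the degree of the curve, with two comparison results for nested periodic orbits.
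\end{abstract}

\maketitle

\section{Introduction}

Let $P,Q\in\R[x,y]$ be coprime polynomials with $\max\{\deg P,\deg Q\}=2$. We study the \emph{quadratic system}
\begin{equation}\label{e1}
\dot x=P(x,y),\qquad \dot y=Q(x,y),
\end{equation}
whose vector field we denote by $\X$. A nonconstant polynomial $f\in\C[x,y]$ defines an \emph{invariant algebraic curve} if $\X f=kf$ for some polynomial $k$. This polynomial is the \emph{cofactor} of $f$, and its degree is at most one. A \emph{limit cycle} is an isolated periodic orbit. It is \emph{algebraic} if it lies on an invariant algebraic curve, and \emph{hyperbolic} if its \emph{characteristic exponent} $\chi=\oint\dv\X\,dt$ is not zero.

\smallskip

The second part of Hilbert's 16th problem asks for the maximum number of limit cycles of a polynomial system of given degree. A recent preprint \cite{OA} claims that this number is finite, but its value is unknown even for quadratic systems, where it is at least four \cite{Shi}. For algebraic limit cycles there is a precise conjecture, which appeared soon after the first example was found in 1958 (see \cite{LV2}):
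\begin{center}
\emph{A quadratic system has at most one algebraic limit cycle.}
\end{center}
The main obstacle is that the degree of the invariant curves of quadratic systems is not bounded, so the curves cannot be examined one at a time.

\smallskip

We prove the conjecture in a stronger form: \emph{a quadratic system with any invariant algebraic curve has at most one limit cycle, algebraic or not.}

\smallskip

Section \ref{S.Known} reviews the earlier results. In section \ref{S.Cof} we reduce system \eqref{e1} to an Abel equation and obtain an identity relating the cofactor to the singular points. In section \ref{S.Comp} we compare the integrals of an affine function along two nested periodic orbits. The main results are stated in section \ref{S.Main}. Theorem \ref{T.One} deals with the limit cycles around one focus and is proved in section \ref{P.One}. Theorem \ref{T.Main} is the general statement and is proved in section \ref{P.Main}.

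\section{The known results on the number of limit cycles}\label{S.Known}

The known algebraic limit cycles of quadratic systems have degrees $2$, $4$, $5$ and $6$. They are listed in \cite{AFL}, where Alberich-Carrami\~nana, Ferragut and Llibre relate them by Cremona maps and find a new family of degree $5$.

\smallskip

For curves of degree one the number of limit cycles has long been known. We shall use this result; see Coppel \cite{Co2} or Coll and Llibre \cite{CL}.

\begin{theorem}\label{T.Line}
A quadratic system with a real invariant straight line has at most one limit cycle.
\end{theorem}

Zegeling and Kooij \cite{ZK} proved the same bound for an invariant parabola, and Chavarriga and Garc\'ia \cite{CG} studied invariant cubics. Uniqueness and hyperbolicity for explicit families with an algebraic limit cycle were obtained by Chavarriga, Giacomini and Llibre \cite{CGL}, Giacomini and Grau \cite{GGr}, and Gasull and Giacomini \cite{GGi}.

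\smallskip

For curves of arbitrary degree, Llibre and Valls \cite{LV1,LV2,LV3} proved the conjecture under hypotheses on the singular points at infinity. Chavarriga, Garc\'ia and Sorolla \cite{CGS} excluded two non-nested limit cycles lying on different irreducible curves, and very recently Cao and Llibre \cite{CaL} excluded two nested ones. Hence all the algebraic limit cycles lie on one irreducible curve. As noted in \cite{CaL}, this leaves open how many of them that curve can carry. Our proof does not use these partial results.

\smallskip

Several of our tools have earlier sources. The reduction to an Abel or Li\'enard equation is the classical one of Cherkas, see \cite{Co2}. Section \ref{S.Comp} develops the comparison method of Zhang Zhifen \cite{Zh}. Time averages of cofactors are used in \cite{GGi,CaL}. The values of a cofactor at the singular points are studied in \cite{CGG}, and Lemma \ref{L.Chord} is the idea behind \cite[Theorem 2.4]{CG}.

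\section{The cofactor of an invariant algebraic curve}\label{S.Cof}

In sections \ref{S.Cof} and \ref{S.Comp} we make the following assumption.
\begin{enumerate}
\item[(H)] System \eqref{e1} has a limit cycle, it has no real invariant straight line, and it has an invariant curve $f=0$ with $f$ real and irreducible in $\R[x,y]$.
\end{enumerate}
Let $k$ be the cofactor of $f$, and set
\[
\ell=\dv\X-k,\qquad \W=\{\sigma k+\tau\ell:\ \sigma,\tau\ge0,\ (\sigma,\tau)\ne(0,0)\}.
\]
If $k\ell\le0$ at a point, then some element of the cone $\W$ vanishes at that point.

\subsection{Periodic orbits}

A \emph{contact point} of a straight line is a point of the line where the normal component of $\X$ vanishes. By (H), a real line has at most two of them, counted with multiplicity. The following facts are classical, see \cite{Co1}.
\begin{itemize}
\item A periodic orbit bounds a strictly convex disk. This disk contains exactly one singular point $O$, and the eigenvalues at $O$ are not real.
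\item A line meeting the open disk has exactly one contact point in the closed disk.
\item Two periodic orbits with disjoint disks have opposite orientations.
\end{itemize}
Thus, inside a limit cycle, the rays from $O$ are transversal to the flow and the return map is analytic up to $O$. So a limit cycle surrounds only finitely many periodic orbits, all of them limit cycles. We call the innermost one the \emph{first limit cycle} around $O$.

\smallskip

Let $Z\subset\CP^2$ be the intersection of the conics obtained by homogenizing $P$ and $Q$ to degree two. It has four points counted with multiplicity, no three of them are on a line, and $O$ is a simple one. At points at infinity we evaluate affine functions after homogenizing them to degree one. The sign of $k\ell$ is then well defined at every real point of $Z$.

\smallskip

For a periodic orbit $\gamma$ we write $I_\gamma(H)=\oint_\gamma H\,dt$. Take a ray from $O$ with an affine parameter $s$ which is zero on $\gamma$ and positive outside. Let $\pi(s)$ be the return map, and let $I_s(H)$ be the integral of $H\,dt$ along the arc of orbit from $s$ to $\pi(s)$. Statement (a) below is in \cite{GGr}.

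\begin{lemma}\label{L.Int}
\begin{enumerate}[{\rm (a)}]
\item One of the numbers $I_\gamma(k)$, $I_\gamma(\ell)$ is zero and the other is $\chi(\gamma)$.
\item Suppose that $\pi(s)=s+cs^m+O(s^{m+1})$ with $c\neq0$ and $m\ge2$. Let $\epsilon=1$ if $f$ vanishes on $\gamma$, and $\epsilon=0$ otherwise. Then
\[
I_s(k)=\epsilon cs^{m-1}+O(s^m),\qquad I_s(\ell)=(m-\epsilon)cs^{m-1}+O(s^m).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The singular locus of the curve $f=0$ is finite and invariant, so it does not meet $\gamma$. Hence the restriction of $f$ to the ray has order $\epsilon$ at $s=0$. Both statements follow from $I_s(k)=\log\big(f(\pi(s))/f(s)\big)$ and from Liouville's formula $I_s(\dv\X)=\log\pi'(s)+O(|\pi(s)-s|)$.
\end{proof}

\begin{lemma}\label{L.Chord}
Let $S\ne O$ be a real point of $Z$, and let $k_S$ be a nonzero affine function vanishing at $O$ and $S$. There are a nonzero linear form $u$ and an affine function $h$ such that $\X u=k_Sh$. The function $h$ has no zeros in the closed disk of any periodic orbit $\gamma$ around $O$, and
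\begin{equation}\label{E.Area}
I_\gamma(k_S)=\oint_\gamma\frac{du}{h}=\iint\frac{du\wedge dh}{h^2},
\end{equation}
where the disk has the orientation of $\gamma$. Either $h$ is constant, or $I_\gamma(k_S)$ has the same nonzero sign for all these orbits.
\end{lemma}

\begin{proof}
Some nontrivial combination $\X u$ of $P$ and $Q$ vanishes at a third point of the line $OS$, and hence on the whole line. This gives $h$. If $h$ is not constant then $du\wedge dh\ne0$, since otherwise the line $h=0$ would be invariant.

By strict convexity $\X u$ has exactly two zeros on $\gamma$, and both are on $k_S=0$. So if the line $h=0$ meets the closed disk, either it is the line $k_S=0$, or it is tangent to $\gamma$ at one of these two points. The first case is impossible because $O$ is nondegenerate. In the second case $du\wedge dh=0$, which has been excluded. Now \eqref{E.Area} is Stokes' formula.
\end{proof}

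\subsection{Reduction to an Abel equation}

Choose a real direction which is a zero of the cubic form $xQ_2-yP_2$, where $P_2$ and $Q_2$ are the quadratic parts, and make it vertical. Then $P$ has no term in $y^2$. It does depend on $y$, because there are periodic orbits. After an affine change we obtain one of the forms
\[
\text{(I)}\quad P=1+xy,\qquad\qquad \text{(II)}\quad P=y+\varepsilon x^2.
\]
The remaining form $P=xy$ is excluded by (H). Let $a$ be the coefficient of $y^2$ in $Q$. Set $\rho=x$ in form (I) and $\rho=1$ in form (II). With $w=P$ the system becomes
\begin{equation}\label{E.Abel}
\dot x=w,\qquad \rho\,\dot w=Aw^2+B(x)w+C(x),
\end{equation}
where $A$ is constant, $\deg B\le2$ and $\deg C\le4$. In form (II) we have $A=a$ and $C=Q(x,-\varepsilon x^2)$. In form (I) we have $C=x^2Q(x,-1/x)$ and
\[
A=a+1,\qquad B(0)=-(2a+1),\qquad C(0)=a.
\]
The finite singular points are the points $(x_j,0)$ with $C(x_j)=0$ and $\rho(x_j)\ne0$. The Jacobian determinant at such a point is $-C'(x_j)/\rho(x_j)$.

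\smallskip

An affine function $H$ can be written as $\rho H=H_yw+\hat H(x)$, where $\hat H$ is a polynomial of degree at most two. Along an arc of orbit on which $\rho\ne0$ and whose ends have the same abscissa we have $\int H\,dt=\int\hat H\,dt/\rho$. We set
\[
K=\hat k,\qquad L=\hat\ell .
\]
Since $\rho\dv\X=(2A-\rho')w+B$, we have $K+L=B$.

\smallskip

Except in form (II) with $\varepsilon=0$, the conic $P=0$ is smooth and $x\in\CP^1$ parameterizes it. Then $H\mapsto\hat H$ is injective, and $Z$ corresponds to the roots of $C$ regarded as a quartic form. At a real point $S\in Z$ with parameter $x_S$, the signs of $k\ell(S)$ and $KL(x_S)$ agree. Here the value of $\hat H$ at $\infty$ means its coefficient $\hat H_2$ of $x^2$. In the same way, $C_4$ is the coefficient of $x^4$ in $C$.

\smallskip

The next identity contains most of the information on $f$ that we need.

\begin{proposition}\label{P.M}
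There are a constant $\kappa$ and integers $G_j$ such that
\begin{equation}\label{E.M}
M(x):=\frac{K(x)L(x)}{C(x)}=\kappa-\sum_jG_j\frac{\rho(x)}{x-x_j},
\end{equation}
where the sum runs over the distinct finite singular points. In form {\rm(II)} we have $\kappa=N(2-N)A$, where $N=\deg_yf\geq1$.
\end{proposition}

\begin{proof}
No factor of $P$ depends on $x$ alone, so $N\ge1$. Write $f=c(x)\prod_{i=1}^N(w-w_i(x))$. The $w_i$ are distinct nonzero algebraic functions, and they satisfy
\begin{equation}\label{E.wi}
\rho\,w_iw_i'=Aw_i^2+Bw_i+C .
\end{equation}
It follows that $\rho\,\X(w-w_i)=(w-w_i)(Aw-C/w_i)$. Therefore
\begin{equation}\label{E.K}
K=-C\sum_i\frac1{w_i},\qquad\qquad \rho\,\frac{(w_i-w_n)'}{w_i-w_n}=A-\frac{C}{w_iw_n}\quad(i\ne n).
\end{equation}
Summing the second equality over $n\ne i$ gives $(N-1)A+K/w_i+C/w_i^2$. Subtracting this from $\rho w_i'/w_i=A+B/w_i+C/w_i^2$ we get
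\[
\rho\left(\log\frac{w_i}{\prod_{n\ne i}(w_i-w_n)}\right)'=(2-N)A+\frac{L}{w_i}.
\]
Now we sum over $i$. The function $R=\prod_iw_i\big/\prod_{i\ne n}(w_i-w_n)$ is rational in $x$, and
\begin{equation}\label{E.R}
\frac{KL}{C}=N(2-N)A-\rho\,\frac{R'}{R}.
\end{equation}
This is \eqref{E.M} with $G_j=\ord_{x_j}R$.
\end{proof}

In particular $M$ has only simple poles, it is finite at $\infty$, and in form (I) it is finite at $0$. We write $\kappa_\infty=M(\infty)$. Then
\[
K_2L_2=\kappa_\infty C_4,\qquad\text{and, in form (I),}\qquad K(0)L(0)=a\kappa,\quad\kappa_\infty=\kappa-\textstyle\sum_jG_j .
\]

\subsection{Local invariants}

\begin{lemma}\label{L.Local}
Let $p_j=(x_j,0)$ be a real or complex singular point with nonzero eigenvalues $\lambda$ and $\mu$. Then $k\ell(p_j)=G_j\lambda\mu$ and $G_j\le1$. Moreover:
\begin{enumerate}[{\rm (a)}]
\item at a real saddle $G_j\in\{0,1\}$, and so $k\ell(p_j)\le0$;
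\item at a real point with non-real eigenvalues $G_j=0$;
\item if $G_j\le0$, then some element of $\W$ vanishes at $p_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first equality is obtained by taking residues in \eqref{E.M}. Expand the $w_i$ in Puiseux series at $x_j$. Comparing orders in \eqref{E.wi} we see that each $w_i$ has order $0$ or $1$. Those of order $0$ take distinct values at $x_j$, by the uniqueness of solutions. Those of order $1$ have an eigenvalue $\lambda_i$ as slope. If there are $m$ of the latter, then
\[
G_j=m-\sum_{i\ne n}\ord(w_i-w_n)\le m-m(m-1)\le1,\qquad k(p_j)=\sum_i\frac{\lambda\mu}{\lambda_i},
\]
where the sums run over these $m$ branches. By \eqref{E.K}, if two of them have the same slope $\lambda$, then their difference has order $\mu/\lambda$.

Suppose that $\lambda/\mu\notin\Q_{>0}$. Then each eigenvalue is the slope of at most one branch. So $G_j=1$ when $m=1$, and $G_j=0$ otherwise. This gives (a), and also (c) in this case. It gives (b) too, because $m=1$ would make the real number $k(p_j)$ an eigenvalue.

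If $\lambda/\mu\in\Q_{>0}$, then $k(p_j)/\lambda$ and $\ell(p_j)/\lambda$ are real and their product has the sign of $G_j$. This completes the proof of (c).
\end{proof}

\begin{lemma}\label{L.Real}
If all the points of $Z$ are real, then $k\ell\le0$ at some point of $Z$ which is not a finite singular point with positive determinant.
\end{lemma}

\begin{proof}
If $C$ has a multiple root $x_j$ with $\rho(x_j)\ne0$, then $KL(x_j)=0$ by \eqref{E.M}. If there is a finite saddle we use Lemma \ref{L.Local}(a). Otherwise $C$ has at most one root in each component of $\{\rho\ne0\}$, because the determinants at consecutive simple roots have opposite signs.

If $P=0$ is smooth, then $Z$ has a point with $x_S=\infty$ or with $\rho(x_S)=0$. Since $M$ is finite there, $KL(x_S)=0$. If $P=y$, then $\deg C=1$, so $(1:0:0)\in Z$. Since $\deg KL\le1$, the product $k\ell$ vanishes at this point.
\end{proof}

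We also need the behavior of the $w_i$ at $x=0$ and $x=\infty$. In form (I), the non-vertical zeros of $xQ_2-yP_2$ are the directions $(1,\omega)$ with
\begin{equation}\label{E.om}
(a-1)\omega^2+B_2\omega+C_4=0 .
\end{equation}

\begin{lemma}\label{L.Ends}
Assume that the system is in form {\rm(I)}.
\begin{enumerate}[{\rm (a)}]
\item If $a\ge1$, then $\kappa=A$ or $\kappa\le2$. If $a\le-1$, then $\kappa=A$ or $\kappa\ge0$.
\item If $a\ge1$ and $C_4<0$, then $\kappa_\infty\in\{0,a-1\}$.
\item If $0<a<1$ and the roots of \eqref{E.om} are not real, then $\kappa_\infty=0$. Moreover $K_2=L_2=0$, or $L$ is a constant multiple of $x$, or $\kappa=2$.
\item If $0<a<1$, $C_4<0$ and the roots of \eqref{E.om} are real, then another choice of the vertical direction gives form {\rm(I)} with $a\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a>0$ or $a\le-1$. As $x\to0$, each $w_i$ tends to $\infty$ or to a root of $(w-1)(Aw-a)$. Let $n_1$ and $n_*$ be the numbers of branches tending to $1$ and to $a/A$, with $n_*=0$ if $A=0$. If two branches tended to $a/A$, then by \eqref{E.K} their difference would have order $-A/a<0$, which is absurd. Hence $n_*\le1$. Also by \eqref{E.K}, $K(0)=-an_1-An_*$.

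If $n_*=0$ then $K(0)=-an_1$, and if $n_*=1$ then $L(0)=-a(1-n_1)$. So one of $K(0)$, $L(0)$ equals $-ae$ with $e\in\mathbb Z$. Since their sum is $-(2a+1)$,
\[
\kappa=e\big(1-a(e-2)\big).
\]
For $e=1$ this equals $A$. For $e\le0$ and for $e\ge2$ it satisfies the inequalities in (a).

Now let $C_4<0$ and $\omega_i=w_i/x^2$. As $x\to\infty$, each $\omega_i$ tends to $\infty$ or to a root of \eqref{E.om}, and $K_2=-C_4\sum_i1/\omega_i(\infty)$. If two of them tend to the same root $\omega$, then by \eqref{E.K} their difference behaves like $x^\nu$ with $\nu=a-1-C_4/\omega^2$. So $\nu$ must be real and negative.

In (b) the roots are real and $\nu>0$, so each root is the limit of at most one branch. If no root is a limit, then $K_2=0$. If two roots are limits, then $K_2=B_2$ and $L_2=0$. If exactly one root $\omega$ is a limit, then $K_2=-C_4/\omega$ and $L_2=-(a-1)\omega$. Statement (b) follows from $\kappa_\infty=K_2L_2/C_4$.

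In (c), an unbounded $\omega_i$ would behave like $x^{a-1}$ at $\infty$, and an unbounded $w_i$ like $x^A$ at $0$. Both are absurd, so $n_1+n_*=N$. Since $f$ is real, each root of \eqref{E.om} is the limit of $N/2$ branches, and $K_2=NB_2/2$. If $B_2=0$, then $K_2=L_2=0$. If $B_2\ne0$, then $\nu=(a-1)(1-\bar\omega/\omega)$ is not real, so $N=2$ and $L_2=0$. In this last case $n_*=0$ gives $\kappa=2$, and $n_*=1$ gives $L(0)=0$.

In (d) the roots $\omega$ and $\omega'$ have the same sign, and we may assume $0<\omega'/\omega\le1$. The quadratic part of $\X(y-\omega x)$ is $(y-\omega x)\big(ay+(1-a)\omega'x\big)$, and $P_2(1,\omega)=\omega$. Hence the direction $(1,\omega)$ leads to form (I), with $a$ replaced by $\omega/(a\omega+(1-a)\omega')\ge1$.
\end{proof}

\subsection{Two criteria for uniqueness}

The case $H=\ell$, $u=0$ of the next lemma is contained in \cite{CFL}.

\begin{lemma}\label{L.Nondeg}
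No $H\in\W$ is of the form $\X u$ with $u$ affine. In particular $\hat H\not\equiv0$ for every $H\in\W$.
\end{lemma}

\begin{proof}
Let $\sigma k+\tau\ell=\X u$, and let $\gamma$ be a limit cycle. We recall that a nonconstant analytic first integral excludes limit cycles. If $\tau=0$, then $fe^{-u/\sigma}$ is such a first integral. If $\sigma,\tau>0$, then $\chi(\gamma)=0$ and $I_s(H)=O(|\pi(s)-s|)$, against Lemma \ref{L.Int}(b). So we may assume $\ell=\X u$.

Suppose that $u$ is not constant. Then $x=u$ and $y=\X u$ are coordinates, since there are periodic orbits. They give form (II) with $\varepsilon=0$, $\ell=y$ and $L=0$. As $R$ is rational, \eqref{E.R} forces $(2-N)A=0$. On the other hand the coefficient of $y$ in $k$ is $NA+c'/c$, so the polynomial $c(x)$ is constant. Then the coefficient of $y$ in $\ell$ is $(2-N)A=0$, a contradiction.

Thus $\ell=0$. By Lemma \ref{L.Int}, $\gamma$ is hyperbolic and $I_\gamma(k)\neq0$. So $f$ vanishes on $\gamma$, and therefore $f$ is irreducible over $\C$. The form $(P\,dy-Q\,dx)/f$ is closed and has a simple pole. Hence it equals $\lambda\,df/f+dg$, with $\lambda\in\R$ and $g\in\R[x,y]$. Then $fe^{g/\lambda}$, or $g$ if $\lambda=0$, is a nonconstant analytic first integral, a contradiction.

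Finally, $\hat H\equiv0$ implies that $H$ is zero or a multiple of $\X x$.
\end{proof}

Let $\gamma$ be the first limit cycle around $O$. Reversing the time if necessary, we assume that $O$ attracts the interior of $\gamma$. Then $\dv\X(O)\le0\le\chi(\gamma)$. By Lemma \ref{L.Local}(b) we have $k\ell(O)=0$. Together with Lemma \ref{L.Int}(a) this gives
\begin{equation}\label{E.Sign}
H(O)\le0\le I_\gamma(H)\qquad\text{for all }H\in\W .
\end{equation}

We say that $H\in\W$ is \emph{definite} if its integral has the same nonzero sign on all the periodic orbits around $O$. We say that $H$ is \emph{expanding} if the following two conditions hold:
\begin{itemize}
\item $I_{\gamma'}(H)>I_\gamma(H)$ for every periodic orbit $\gamma'$ surrounding $\gamma$;
\item if $\chi(\gamma)=0$, then on some ray $I_s(H)-I_\gamma(H)\ge c_0s$, for some $c_0>0$ and all small $s>0$.
\end{itemize}
By Lemmas \ref{L.Chord} and \ref{L.Nondeg},
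\begin{equation}\label{E.Two}
\text{every $H\in\W$ vanishing at $O$ and at another real point of $Z$ is definite.}
\end{equation}

\begin{lemma}\label{L.Crit}
If some $H\in\W$ is definite or expanding, then $\gamma$ is hyperbolic and it is the only limit cycle around $O$.
\end{lemma}

\begin{proof}
On each periodic orbit the integral of $H$ is a nonnegative multiple of $\chi$. So if $H$ is definite, all the periodic orbits around $O$ are hyperbolic and have the same stability. Two consecutive ones cannot have this property.

Let $H$ be expanding, and suppose that $\chi(\gamma)=0$. Since $\gamma$ repels its interior, in Lemma \ref{L.Int}(b) either $m\ge3$, or $m=2$ and $c<0$. In both cases $I_s(H)\le O(s^2)$, a contradiction. Hence $\chi(\gamma)>0$. A next limit cycle $\gamma'$ would have $\chi(\gamma')\le0$. Then $I_{\gamma'}(H)\le0\le I_\gamma(H)$, which is again a contradiction.
\end{proof}

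\section{Comparing nested periodic orbits}\label{S.Comp}

Throughout this section $\gamma$ is the first limit cycle around $O$, and \eqref{E.Sign} holds.

\subsection{The case in which $Z$ is real}

\begin{proposition}\label{P.Real}
Assume that all the points of $Z$ are real, and that $H\in\W$ vanishes at a point $S\in Z\setminus\{O\}$. Then $H$ is definite or expanding.
\end{proposition}

\begin{proof}
By \eqref{E.Two} we may assume that $H(O)<0$. Choose $p\in Z\setminus\{O,S\}$. If there is no such point, then $S$ is a triple point and we take $p=S$. We shall use the pencil of lines through $p$.

\smallskip

\emph{Coordinates.} Fix a periodic orbit $\gamma'$ which surrounds $\gamma$ or equals it. Choose homogeneous coordinates $(X:Y:T)$ such that $p=(0:0:1)$, the affine plane is $X+\theta T=1$, and $X>0$ on the closed disk of $\gamma'$. Here $\theta=1$ if $p$ is finite, and $\theta=0$ otherwise. Since $p\in Z$,
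\[
\dot Y=Tm_1+q_1,\qquad \dot T=Tm_2+q_2,\qquad \dot X=-\theta\dot T,
\]
with linear forms $m_i$ and quadratic forms $q_i$ in $X,Y$. Write $H=H_0(X,Y)+H_1T$, and define the binary forms
\[
\alpha=Xm_1+\theta Ym_2,\quad \beta=Xq_1+\theta Yq_2,\quad D=m_1q_2-m_2q_1,\quad D_H=\alpha H_0-\beta H_1 .
\]
The forms $D$ and $D_H$ are cubic. Set $u=Y/X$, $\xi=T/X$ and $d\tau=X\,dt$, and evaluate all the forms at $(1,u)$. Then $du/d\tau=\alpha\xi+\beta$.

Let $\Lambda=T$ if $\theta=0$, and $\Lambda=-\log X$ if $\theta=1$. In both cases $\Lambda$ is an increasing function of $\xi$, and $d\Lambda/d\tau=m_2\xi+q_2$. Eliminating $\xi$ we get, along the orbits,
\begin{equation}\label{E.Forms}
H\,dt=\frac{D_H}{\alpha}\,d\tau+\frac{H_1}{\alpha}\,du,\qquad d\Lambda=\frac{D}{\alpha}\,d\tau+\frac{m_2}{\alpha}\,du .
\end{equation}

Every line $u=\text{const}$ meeting $\gamma'$ has a contact point in the closed disk, and it is not invariant. Hence $\alpha\ne0$ on the range of $u$ on $\gamma'$. A zero of $D$ in this range makes the contact point singular. So $u_O=u(O)$ is the only such zero, and it is simple because $O$ is nondegenerate.

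Let $g=-D/|\alpha|$. For every Lipschitz function $\varphi(u)$ and every periodic orbit in the disk, \eqref{E.Forms} and an integration by parts give
\begin{equation}\label{E.Width}
\oint\varphi g\,d\tau=\int\varphi'(u)\,\Delta\Lambda(u)\,du .
\end{equation}
Here $\Delta\Lambda(u)\ge0$ is the increment of $\Lambda$ along the chord that the orbit cuts on the line. Taking $\varphi=u-u_O$ we see that $g$ has the sign of $u-u_O$.

\smallskip

\emph{The ratio $D_H/D$.} The forms $D$ and $D_H$ have a common real root different from $u_O$. Indeed, if $S\ne p$ they vanish at the direction of $S$, which is not $u_O$ because $O$, $S$ and $p$ are not collinear. If $S=p$, then $H_1=0$ and $m_1$, $m_2$ are linearly dependent. Their common root is then a root of $\alpha$, of $D$ and of $D_H$.

Let $d(u)$ be the third linear factor of $D$, chosen positive on the range of $\gamma'$. The function $\zeta=(u-u_O)/d(u)$ is increasing, and
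\[
\frac{D_H}{\alpha}=g\,\Phi,\qquad \Phi=\frac{c_{-1}}{\zeta}+c_0+c_1\zeta ,
\]
for some constants $c_i$. Both $g/\zeta$ and $g\zeta$ are nonnegative, and $\oint g\,d\tau=0$. From $H(O)<0$ we get $c_{-1}<0$. Then $I_\gamma(H)\ge0$ gives $c_1>0$. Hence $\Phi$ is increasing on each side of $u_O$, and it tends to $-\infty$ as $u\to u_O^+$.

\smallskip

\emph{Comparison.} Let $[l,r]$ be the range of $u$ on $\gamma$. If $\Phi\le\Phi(l)$ on $(u_O,r]$, then $g(\Phi-\Phi(l))\le0$ on $[l,r]$. This gives $I_\gamma(H)<0$, which is false. So $\Phi(u_1)=\Phi(l)$ for some $u_1\in(u_O,r)$.

Let $\varphi=\Phi(l)$ on $[l,u_1]$, and $\varphi=\Phi$ elsewhere. This function is nondecreasing. The function $g(\Phi-\varphi)$ is nonpositive on $[l,r]$, negative at $u_O$, and zero outside $[l,r]$. We have
\[
\oint H\,dt=\oint\varphi g\,d\tau+\oint g(\Phi-\varphi)\,d\tau .
\]
By \eqref{E.Width}, the first term does not decrease when we pass from $\gamma$ to a larger orbit $\gamma'$. The second term increases strictly. Indeed $d\tau=|du|/|\alpha\xi+\beta|$, and on each line $|\alpha\xi+\beta|$ grows as we move away from the contact point.

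The same computation applies to the arc from $s$ to $\pi(s)$ on a ray contained in $u=u_O$. Formula \eqref{E.Width} then has a boundary term $O(|\pi(s)-s|)$, which is $O(s^2)$ if $\chi(\gamma)=0$. The second term increases by at least a positive multiple of $s$, coming from a neighborhood of $u_O$. So $H$ is expanding.
\end{proof}

\subsection{Comparison in the Abel equation}

Assume now that the conic $P=0$ is smooth. Let $x_O$ be the abscissa of $O$. Let $J$ be the largest open interval containing $x_O$ in which $\rho C$ has no other zero. The periodic orbits around $O$ lie in the strip $x\in J$. Indeed, the line $\rho=0$ has no contact point, and the only contact point of a line $x=x_j$ is singular.

In this subsection we only use that \eqref{E.Abel} holds with $\rho>0$ on $J$ and $B=K+L$. Then $C$ has the sign of $x_O-x$ on $J$. These properties are preserved by time reversal and by the \emph{reflection} $(x,w)\mapsto(-x,-w)$. So are the product $KL$ and the function
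\[
U(x)=\frac1{|C(x)|}\exp\int\frac{A-M(x)}{\rho(x)}\,dx .
\]
Note that $M$ is regular at $x_O$ by Lemma \ref{L.Local}(b). For a function $b(x)$ we write $I_\gamma(b)=\oint_\gamma b\,dt/\rho$, so that $I_\gamma(\hat H)=I_\gamma(H)$.

\smallskip

For a locally Lipschitz function $\varphi(x)$ set
\[
\RR[\varphi]=\rho\varphi'+A\varphi-\varphi^2(B-\varphi C).
\]
The equation $\RR[\varphi]=0$ says that $w=-1/\varphi$ is an orbit. Inequalities for $\RR[\varphi]$ are understood almost everywhere.

\begin{lemma}\label{L.Ric}
\begin{enumerate}[{\rm (a)}]
\item Let $w_-(x)\le w_+(x)$ be the two arcs of a periodic orbit $\gamma'$, and assume that $\RR[\varphi]$ does not change sign on their domain. Then $1+\varphi w>0$ on $\gamma'$, and
\[
I_{\gamma'}(\varphi C)=-\int\frac{\RR[\varphi]}{\rho}\left[\frac{w}{1+\varphi w}\right]_{w_-}^{w_+}dx .
\]
\item Let $[l,r]$ be the range of $x$ on $\gamma$, and let $H\in\W$ satisfy $H(O)<0$. Suppose that $\RR[\varphi]\le0$ on $J$, that $\hat H\le\varphi C$ on $[l,r]$, and that $\hat H\ge\varphi C$ on $J\setminus[l,r]$. Then $H$ is expanding.
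\end{enumerate}
\end{lemma}

\begin{proof}
The function $\eta=1+\varphi w$ satisfies
\[
\rho\,\dot\eta=\big(\varphi C+(B-\varphi C)\varphi w\big)\eta+w^2\,\RR[\varphi].
\]
Multiplied by a suitable positive integrating factor, $\eta$ is thus monotone along $\gamma'$. It is periodic and equals $1$ where $w=0$, so it is always positive. We divide by $\rho\eta$ and integrate, using $w\,dt=dx$. This gives (a).

Since $w/(1+\varphi w)$ increases with $w$, the integral of $\varphi C$ does not decrease when we pass from $\gamma$ to a larger orbit. The integral of $\hat H-\varphi C$ increases strictly. Indeed, over $[l,r]$ the integrand is nonpositive, it is negative near $x_O$, and $dt=|dx|/|w|$ is smaller on the larger orbit. Outside $[l,r]$ the integrand is nonnegative.

For the arc from $s$ to $\pi(s)$ on a ray contained in $x=x_O$, we still have $\eta>0$ by continuity. Formula (a) then has a boundary term $O(|\pi(s)-s|)$, and the integral of $\hat H-\varphi C$ increases by at least a positive multiple of $s$. This proves (b).
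\end{proof}

The link with Proposition \ref{P.M} is the following. For any function $b(x)$ we have $b(B-b)=KL-(b-K)(b-L)$. Hence, where $bC\ne0$,
\begin{equation}\label{E.Key}
\RR\left[\frac bC\right]=\frac bC\left(\rho\,\big(\log|bU|\big)'+\frac{(b-K)(b-L)}{C}\right).
\end{equation}
The last term vanishes for $b=K$ and for $b=L$.

\smallskip

Let $x_*\in(\R\cup\{\infty\})\setminus J$. Let $s_*$ be a polynomial of degree at most one which is positive on $J$ and vanishes at $x_*$; it is constant if $x_*=\infty$. Define on $J$ the positive analytic function
\[
\psi=|x-x_O|\,s_*\,U .
\]

\begin{proposition}\label{P.Comp}
Assume that $\psi$ is monotone on $J$ and that one of the following conditions holds:
\begin{enumerate}[{\rm (i)}]
\item $\psi$ is constant;
\item $K(x_*)=L(x_*)=0$;
\item $KL(x_*)\le0$, and $k\ell(S)\le0$ at some real point $S\in Z\setminus\{O\}$.
\end{enumerate}
Then some element of $\W$ is definite or expanding.
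\end{proposition}

\begin{proof}
After a reflection we may assume that $\psi$ is nondecreasing. We use the increasing coordinate $z=(x-x_O)/s_*$ on $J$. For $H\in\W$ the quotient $\hat H/s_*^2$ is a polynomial in $z$ of degree at most two, which we denote by $H(z)$. Its coefficient of $z^2$ has the sign of $\hat H(x_*)$, and
\[
|\hat HU|=\psi\,|H(z)/z| .
\]
The words convex and concave refer to $z$ and include the affine case. Let $[l,r]$ be the range of $z$ on $\gamma$, so that $l<0<r$.

Write $\{k,\ell\}=\{E,F\}$ with $E(0)=0$ and $F(0)\le0$. Put $E(z)=zE_1(z)$, where $E_1\not\equiv0$ by Lemma \ref{L.Nondeg}. In case (iii) we may assume that $F(0)<0$. Indeed, otherwise \eqref{E.Two} applies to an element of $\W$ vanishing at $S$.

\smallskip

\emph{Step 1. $E_1$ has no positive zero.} Let $J'$ be the part of $J$ to the right of the zero of $E_1$, with $J'=J$ if there is no zero. Take $\varphi=\hat E/C$ on $J'$ and $\varphi=0$ elsewhere. Suppose that $E_1>0$ on $J'$. Then $\varphi\le0$ and $\hat E\ge\varphi C$. Since $\psi E_1$ is nondecreasing on $J'$, \eqref{E.Key} gives $\RR[\varphi]\le0$. If $E_1<0$ on $J'$, all these inequalities are reversed. By Lemma \ref{L.Ric}(a), $E$ is definite unless both $\psi$ and $E_1$ are constant.

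Suppose that both are constant. Then $\RR[\hat E/C]=0$. So $E$ has zero integral on every periodic orbit around $O$, and $I_s(E)=O(|\pi(s)-s|)$. Write $F=F(0)+\lambda E+F_2z^2$.
\begin{itemize}
\item If $F_2\le0$, then $I_\gamma(F)\ge0$ forces $F=\lambda E$. Then $\chi(\gamma)=0$ and $I_s(\dv\X)=O(|\pi(s)-s|)$, against Lemma \ref{L.Int}(b).
\item If $F_2>0$ and $F(0)=0$, then $F$ is definite.
\item If $F_2>0>F(0)$, we reflect if necessary to get $E'(0)>0$, and we continue with case (A) below.
\end{itemize}

Step 1 covers (ii), where $E_1$ is constant. It also covers (i), where we are free to reflect. In case (iii), if $E_1$ has a positive zero $z_E$, we use $KL(x_*)\le0$. Altogether we are left with $F(0)<0$ and one of the following cases:
\begin{enumerate}
\item[(A)] $E'(0)>0$, $E$ is concave and $F$ is convex;
\item[(B)] $E'(0)<0$, $E$ has a zero $z_E>0$, $F$ is concave, and (iii) holds.
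\end{enumerate}
We shall use the following consequence of \eqref{E.Sign}:
\begin{equation}\label{E.Obs}
\text{no $F+\lambda E$ with $\lambda\ge0$ is concave and has zero derivative at $0$,}
\end{equation}
since such a polynomial would be negative everywhere.

\smallskip

\emph{Step 2. Case {\rm(A)} with $F(l)\ge0$, and case {\rm(B)} with $F'(0)\ge0$.} In the first case $E(l)<0\le F(l)$. In the second one $F(l)<0<E(l)$. So some $H=F+\lambda E$ with $\lambda\ge0$ vanishes at $l$.

We claim that $H$ is not concave. Otherwise $H(l)=0>H(0)$ gives $H'(0)<0$. In case (A) we could then add to $H$ a positive multiple of $E$ and contradict \eqref{E.Obs}. In case (B) a convex combination of $F$ and $H$ would contradict \eqref{E.Obs}.

Hence $H=H_2(z-l)(z-z_0)$ with $H_2>0$ and $z_0>0$. Moreover $z_0<r$, because $I_\gamma(H)\ge0$. Divide $H$ by $1+\lambda$, so that $(\hat H-K)(\hat H-L)\le0$. Take $\varphi=\hat H/C$ for $z\ge z_0$, and $\varphi=0$ for $z\le z_0$. For $z>z_0$ we have $C<0$ and $\varphi<0$, and $\psi\,(z-l)(z-z_0)/z$ is increasing. So \eqref{E.Key} gives $\RR[\varphi]\le0$. By Lemma \ref{L.Ric}(b), $H$ is expanding.

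\smallskip

\emph{Step 3. Case {\rm(A)} with $F(l)<0$.} Now $F<0$ on $[l,0]$. Since $I_\gamma(F)\ge0$, we have $F=F_1(z)(z-z_0)$ with $0<z_0<r$, where $F_1$ is affine, nondecreasing and positive on $[l,\infty)$. Let $\varphi_F=\hat F/C$. On each of the intervals $\{F_1>0,\ z<0\}$ and $\{z>z_0\}$, the function $\varphi_F$ is negative and $\psi F_1\,(z-z_0)/z$ is increasing. So $\RR[\varphi_F]\le0$ on both, by \eqref{E.Key}.

Consider the orbit through the point $z=l$, $w=-1/\varphi_F(l)>0$. It stays above $\gamma$ and it cannot blow up, so it is a graph $w_*>0$ over $[l,r]$. The function $\varphi_*=-1/w_*$ satisfies $\RR[\varphi_*]=0$. Therefore $I_\gamma(\varphi_*C)=0$, and $\varphi_F\le\varphi_*$ on $[l,0)$. On $(0,z_0]$ we have $\varphi_F\ge0>\varphi_*$. Thus $\hat F\le\varphi_*C$ on $[l,z_0]$, with strict inequality at $0$.

This inequality cannot hold on all of $[l,r]$, because $I_\gamma(F)\ge0$. So there is a first $z_1\in(z_0,r)$ where $\varphi_F=\varphi_*$. Define $\varphi=\varphi_*$ on $[l,z_1]$, $\varphi=0$ where $F_1\le0$, and $\varphi=\varphi_F$ elsewhere. This function satisfies the hypotheses of Lemma \ref{L.Ric}(b), so $F$ is expanding.

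\smallskip

\emph{Step 4. Case {\rm(B)} with $F'(0)<0$.} Now $F<0$ on $[0,\infty)$, so $EF>0$ on $(0,z_E)$. The point $S$ of (iii) does not correspond to a point of this interval. Consequently $\hat E(x_S)\ge0$ and $\hat F(x_S)\le0$.

Redefine the coordinate $z$ using $x_*=x_S$. In the new coordinate $E=E'(0)z+E_2z^2$ with $E'(0)<0\le E_2$, and $F$ is concave. Since $I_\gamma(F)\ge0$, the polynomial $F$ is positive somewhere on $\gamma$, necessarily at a point with $z<0$. Hence $F'(0)<0$.

The polynomial $z$ corresponds to an affine function $k_S$ vanishing at $O$ and $S$. From $F\le F(0)+F'(0)z$ and $I_\gamma(F)\ge0$ we obtain $I_\gamma(k_S)<0$. By Lemma \ref{L.Chord} the integral of $k_S$ is negative on every periodic orbit around $O$. So the integral of $E$ is positive on all of them, and $E$ is definite.
\end{proof}

\section{Main results on limit cycles}\label{S.Main}

Our first theorem concerns the limit cycles around one singular point.

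\begin{theorem}\label{T.One}
Assume that system \eqref{e1} has an invariant algebraic curve and no real invariant straight line. Then each singular point is surrounded by at most one limit cycle, and every limit cycle is hyperbolic.
\end{theorem}

Theorem \ref{T.One} is proved in section \ref{P.One}. The following is our main result.

\begin{theorem}\label{T.Main}
A real quadratic system having a real or complex invariant algebraic curve has at most one limit cycle.
\end{theorem}

Theorem \ref{T.Main} is proved in section \ref{P.Main}. The bound is attained by each of the families in \cite{AFL}, so we obtain the conjecture.

\begin{corollary}\label{C.Conj}
The maximum number of algebraic limit cycles of a quadratic system is one. If a quadratic system has an algebraic limit cycle, then it has no other limit cycle.
\end{corollary}

\begin{corollary}
A quadratic system with two or more limit cycles has no invariant algebraic curve in $\C^2$.
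\end{corollary}

\begin{remark}\rm
The coprimality of $P$ and $Q$ is no restriction. If they have a common factor, then the periodic orbits are those of a system of degree at most one, and there are no limit cycles.
\end{remark}

\begin{remark}\rm
Our results give no bound for the degree of an algebraic limit cycle. Whether this degree can exceed six remains open.
\end{remark}

\section{Proof of Theorem \ref{T.One}}\label{P.One}

If $f$ is a complex invariant polynomial, then $f\bar f$ is real and invariant, and so are its real irreducible factors. So we may assume (H). Let $O$ be a singular point surrounded by a limit cycle. By Lemma \ref{L.Crit} it suffices to find a definite or expanding element of $\W$.

\smallskip

If all the points of $Z$ are real, we apply Lemma \ref{L.Real} and Proposition \ref{P.Real}. So from now on $Z$ consists of $O$, another simple real point $S$, and two non-real conjugate points.

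\smallskip

Suppose first that $P=y$. The non-real points are then at infinity, $\deg C=2$, and $S$ is a finite saddle. By Lemma \ref{L.Local}(a) some $H\in\W$ vanishes at $S$. Here $\deg\hat H\le1$, so $\hat H=c(x-x_S)$, and $c\ne0$ by Lemma \ref{L.Nondeg}. The periodic orbits around $O$ do not meet the line $x=x_S$. Hence $H$ is definite.

\smallskip

In all the other cases the conic $P=0$ is smooth. In form (I) we may assume that $x_O>0$, after changing the signs of $x$, $y$ and $t$. The hypotheses of Proposition \ref{P.Comp} do not depend on the direction of time. Write
\[
C=(x-x_O)\,s(x)\,q(x),
\]
where $q$ is a quadratic polynomial without real roots, and $s$ has degree at most one, is positive on $J$ and vanishes at $x_S$.

If $G_j\le0$ at the roots of $q$, then Lemma \ref{L.Local}(c) gives $H\in\W$ with $\hat H$ a nonzero multiple of $q$. This $H$ is definite. So we assume that $G_j=1$ at both roots of $q$.

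Let $G$ be the integer $G_j$ at $S$ if $S$ is finite, and $G=0$ if $S$ is at infinity. Set $\delta=A-\kappa$. By \eqref{E.M} the factor $q$ cancels in $U$. Up to a positive constant,
\begin{equation}\label{E.psi}
\psi=x^{\delta}s^{G-1}s_*\quad\text{in form (I)},\qquad\qquad \psi=e^{\delta x}s^{G-1}s_*\quad\text{in form (II)}.
\end{equation}
In form (I) we also have $\kappa=\kappa_\infty+2+G$. We distinguish three cases.

\subsection{The case $G=0$}

By \eqref{E.M} we have $KL(x_S)=0$, whether $S$ is finite or not. With $x_*=x_S$ the function $\psi$ is $x^\delta$ or $e^{\delta x}$, which is monotone. Proposition \ref{P.Comp}(iii) applies.

\subsection{The point $S$ is a saddle and $G\ne0$}

Then $G=1$ and $k\ell(S)<0$. To apply Proposition \ref{P.Comp}(iii) we need a point $x_*$ such that $KL(x_*)\le0$ and $\psi$ is monotone. In form (I) we have $x_S>0$, since $O$ and $S$ have determinants of opposite signs.

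\smallskip

\emph{Form {\rm(I)} with $x_S>x_O$.} Here $J=(0,x_S)$, $a>0$ and $C_4>0$. If $\delta\le0$ we take $x_*=x_S$, and $\psi=x^\delta(x_S-x)$ is decreasing. If $\delta>0$, then $\kappa<A$. This implies $\kappa\le2$, directly if $a<1$ and by Lemma \ref{L.Ends}(a) if $a\ge1$. So $K_2L_2=(\kappa-3)C_4<0$. We take $x_*=\infty$, and $\psi=x^\delta$.

\smallskip

\emph{Form {\rm(I)} with $x_S<x_O$.} Here $J=(x_S,\infty)$ and $a<0$. If $\delta\ge-1$ we take $x_*=x_S$, and $\psi=x^\delta(x-x_S)$ is increasing. If $\delta<-1$, then $\kappa>a+2$. This implies $\kappa\ge0$, directly if $a>-1$ and by Lemma \ref{L.Ends}(a) if $a\le-1$. So $KL(0)=a\kappa\le0$. We take $x_*=0$, and $\psi=x^{\delta+1}$.

\smallskip

\emph{Form {\rm(II)}.} Here $\delta=A(N-1)^2$, and $C_4$ has the sign of $x_S-x_O$. If $\delta C_4\le0$ we take $x_*=x_S$, and $\psi=e^{\delta x}|x-x_S|$ is monotone on $J$. Otherwise $N\ge2$ and $AC_4>0$, so $K_2L_2=N(2-N)AC_4\le0$. We take $x_*=\infty$, and $\psi=e^{\delta x}$.

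\subsection{The point $S$ has positive determinant and $G\ne0$}\label{SS.Anti}

The two real roots of $C$ now give determinants of the same sign. So every choice of the vertical direction leads to form (I), with
\[
x_S<0<x_O,\qquad J=(0,\infty),\qquad a>0,\qquad C_4<0 .
\]
By Lemma \ref{L.Ends}(d) we may assume that either $a\ge1$, or $a<1$ and the roots of \eqref{E.om} are not real.

\smallskip

\emph{Let $a\ge1$.} Then $\kappa_\infty\in\{0,a-1\}$ by Lemma \ref{L.Ends}(b). If $G=1$, then $\kappa\ge3$, and Lemma \ref{L.Ends}(a) gives $\delta=0$. With $x_*=\infty$ the function $\psi$ is constant, and Proposition \ref{P.Comp}(i) applies.

If $G<0$, then $k\ell(S)<0$. With $x_*=x_S$ we have
\[
\frac{x\psi'}{\psi}=\delta+G\,\frac{x}{x-x_S}\ \ge\ \delta+G=a-1-\kappa_\infty\ \ge\ 0,
\]
and Proposition \ref{P.Comp}(iii) applies.

\smallskip

\emph{Let $a<1$.} We use Lemma \ref{L.Ends}(c). Since $\kappa_\infty=0$ and $G\ne0$, we have $\kappa\ne2$. If $L$ is a constant multiple of $x$, then $\ell$ is a nonzero constant, so it is definite. Otherwise $K_2=L_2=0$.

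If $G=1$, then Proposition \ref{P.Comp}(ii) applies with $x_*=\infty$ and $\psi=x^\delta$. If $G<0$, then some $H\in\W$ vanishes at $S$. In this case $\hat H$ is a nonzero multiple of $x-x_S$, so $H$ is definite.

\smallskip

This covers all the cases, and Theorem \ref{T.One} is proved.\qed

\section{Proof of Theorem \ref{T.Main}}\label{P.Main}

By Theorems \ref{T.Line} and \ref{T.One} we may assume (H), and it only remains to exclude two limit cycles $\gamma_O$ and $\gamma_S$ surrounding different singular points $O$ and $S$. Let $m_O$ and $m_S$ be their time averages, which lie in the corresponding open disks. Since the integral of an affine function is the period times its value at the time average, \eqref{E.Sign} gives, for either direction of time,
\begin{equation}\label{E.Sep}
H(O)H(m_O)\le0,\qquad H(S)H(m_S)\le0\qquad\text{for all }H\in\W .
\end{equation}

\subsection{The other two points of $Z$ are not real}

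We choose coordinates as in subsection \ref{SS.Anti}. Then $\gamma_O$ lies in $x>0$ and $\gamma_S$ lies in $x<0$. By \eqref{E.Sep}, no $H\in\W$ has $\hat H$ equal to a nonzero multiple of $q$. So $G_j=1$ at the roots of $q$, while $G_j=0$ at $O$ and $S$. Hence
\[
M=\frac{\kappa q-xq'}{q},\qquad \kappa=\kappa_\infty+2\ge2,
\]
where the inequality comes from statements (b) and (c) of Lemma \ref{L.Ends}. The polynomial $\kappa q-xq'$ has constant term $\kappa q(0)$, and its coefficient of $x^2$ is $\kappa-2$ times that of $q$. So it cannot have both a positive and a negative root.

But $M$ has a positive zero. Indeed, if $K$ and $L$ both vanish at $x_O$, then $M(x_O)=0$. Otherwise one of them is nonzero at $x_O$. By \eqref{E.Sep} it vanishes at another point of the range of $x$ on $\gamma_O$, and this point is a zero of $M$. In the same way $\gamma_S$ gives a negative zero of $M$, a contradiction.

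\subsection{All the points of $Z$ are real}

Let $\X u=k_Sh$ as in Lemma \ref{L.Chord}. The function $h$ has no zeros on either disk. Let $v$ be a linear form independent of $u$. At $O$ and at $S$, the Jacobian determinant is a fixed multiple of $h$ times the derivative of $\X v$ along the line $OS$. This derivative has opposite signs at the two points, and both determinants are positive. Therefore $h$ has opposite signs on the two disks, and in particular it is not constant. Since the two cycles have opposite orientations, \eqref{E.Area} gives
\begin{equation}\label{E.Opp}
k_S(m_O)\,k_S(m_S)<0 .
\end{equation}

We claim that $H(O)H(S)\le0$ for every $H\in\W$. Otherwise, since $k\ell$ vanishes at $O$ and at $S$, the divergence has the same nonzero sign at both points. We may assume that it is positive. Then $k$ and $\ell$ are nonnegative at $O$ and $S$, and nonpositive at $m_O$ and $m_S$. At each of the points $O$ and $S$ exactly one of them vanishes. So some $H_0\in\W$ takes the same value $c\ge0$ at $O$ and at $S$, that is, $H_0=c+c'k_S$. Since $H_0\le0$ at $m_O$ and at $m_S$, \eqref{E.Opp} gives $c=c'=0$. This contradicts Lemma \ref{L.Nondeg}, and the claim follows.

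\smallskip

By Lemma \ref{L.Real}, some $H\in\W$ vanishes at a point $p\in Z\setminus\{O,S\}$. This point is not on the line $OS$, so it is on the line $h=0$. By \eqref{E.Sep} and the claim, the line $H=0$ meets the segments $[O,m_O]$, $[S,m_S]$ and $[O,S]$, at points $p_O$, $p_S$ and $p_0$ respectively. By \eqref{E.Opp}, $p_0$ lies on $[p_O,p_S]$. Since $h(p_O)h(p_S)<0$, the point $p$ is finite and also lies on $[p_O,p_S]$.

Interchanging $O$ and $S$ if necessary, we may assume that $p\in[p_0,p_S]$. Then $p$ belongs to the triangle with vertices $O$, $S$ and $p_S$. Hence the line $Op$ meets the segment $[S,p_S]$, which is inside $\gamma_S$. So this line has a contact point inside $\gamma_S$, in addition to the singular points $O$ and $p$. A line with three contact points is invariant, against (H). This completes the proof of Theorem \ref{T.Main}.\qed

\end{document}
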